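\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\lessapprox}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Growth of Sobolev norms on $\R\times\T$]{Subpolynomial growth of Sobolev norms for the cubic NLS on the waveguide $\R\times\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solution of the defocusing cubic Schr\"odinger equation
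\[ i\partial_tu+\Delta_{\R\times\T}u=|u|^2u \]
with data in $H^\infty(\R\times\T)$ satisfies $\|u(t)\|_{H^s}\lesssim\langle t\rangle^{\varepsilon}$ for all $s$ and all $\varepsilon>0$. No smallness or spatial weight is assumed. This is the cylinder version of the bound conjectured by Bourgain for tori; the best previous exponent was $\frac{s-1}{2}+$, due to Takaoka. The main new tool is a moving barrier in frequency space, which limits how often waves trapped in the periodic direction can collide. It is combined with a three-wave Morawetz estimate and with the integrability of the cubic equation on the circle.
\end{abstract}
\maketitle

\section{Introduction}
We consider the Cauchy problem
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=u_0,\qquad (x,y)\in\R\times\T,
\end{equation}
where $\T=\R/2\pi\mathbb Z$ carries its probability measure. The mass $\int|u|^2$ and the energy $\int\frac12|\nabla u|^2+\frac14|u|^4$ are conserved, so the $H^1$ norm stays bounded.

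Takaoka and Tzvetkov \cite{TT} proved local well-posedness in $L^2$. Global well-posedness in $H^s$ was shown for $s>\frac35$ by Deng, Fan, Yang, Zhao and Zheng \cite{DFYZZ}, and for $s>\frac12$, with a polynomial bound on the norm, by Chen, Song, Yang, Zhang and Zheng \cite{CSYZZ}. The latter authors also raise the problem of whether the higher Sobolev norms can grow.

Such growth measures the transfer of energy to high frequencies. On compact manifolds polynomial upper bounds go back to Bourgain \cite{B96}; see also \cite{PTV}. Bourgain \cite{B00} conjectured that on tori the true bound is $\langle t\rangle^\varepsilon$. On $\T^2$, large finite growth was found in \cite{CKSTT10,GK}, and X.~Chen \cite{Chen} has recently constructed unbounded orbits. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} constructed unbounded orbits on $\R\times\T^2$. Their modified scattering theorem also shows that there is no growth on $\R\times\T$ for small, spatially localized data. For general data on $\R\times\T$, the best bound we know of is that of Takaoka \cite{Tak}:
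\begin{equation}\label{Tak}
\|u(t)\|_{H^s}\lesssim\langle t\rangle^{\frac{s-1}2+},\qquad s>1.
\end{equation}
We show that no smooth solution grows at a polynomial rate.

\begin{theorem}\label{main}
Let $u_0\in H^\infty(\R\times\T)=\bigcap_sH^s(\R\times\T)$. For every $s\ge0$ and $\varepsilon>0$ there is $C=C(u_0,s,\varepsilon)$ such that the solution of \eqref{NLS} satisfies
\[ \|u(t)\|_{H^s(\R\times\T)}\le C\langle t\rangle^\varepsilon,\qquad t\in\R. \]
\end{theorem}

\begin{remark}
Estimate \eqref{Tak} needs only $u_0\in H^s$, whereas we use higher derivatives of the data. The theorem leaves open whether the norms are bounded.
\end{remark}

We outline the proof. Fix a large dyadic time $T$, and let $\la$ denote an inequality with a loss $T^\varepsilon$ (see Section \ref{not}). For functions on $\R\times\T$ put $\ip fg=\int f\bar g\,dy$, $f^h=f(\cdot+h,\cdot)$, and
\[ \rho_f=\ip ff,\qquad p_f=\Im\ip{f_x}f,\qquad W(f,g)=\rho_{f_x}\rho_g+\rho_f\rho_{g_x}-2p_fp_g. \]
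We abbreviate $\rho=\rho_u$. The interaction Morawetz estimate \cite{CKSTT04,PV,TV} bounds the space-time integrals of $\rho^3$ and $W(u,u^h)$. A frequency localized version of it controls the derivatives in $x$.

\begin{proposition}[Longitudinal estimate]\label{long}
For every integer $k\ge0$ we have $\sup_{|t|\le2T}\|\partial_x^ku(t)\|_{L^2}\la1$.
\end{proposition}

By interpolation with \eqref{Tak} and a diagonal argument, there is then a function $\nu=\nu(T)=T^{o(1)}$, tending to infinity, such that the part of $u$ with $x$-frequency $|\xi|\ge\nu$ is $O(T^{-\infty})$ in every $H^s$.

The difficulty lies with waves of high frequency $n$ in $y$. They do not escape from the rest of the solution, and the Morawetz estimate does not see their small mass. Let $\Pi_N$ be the projection onto $|n|\ge N$, and put
\[ m_N=\sup_{0\le t\le T}\|\Pi_{N/10}u(t)\|_{L^2}^2. \]
A modified energy reduces the theorem to two estimates that are linear in $m_N$.

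\begin{proposition}[Sextilinear estimate]\label{six}
For $N\ge\nu^3$,
\[ \sup_{h,h'}\int_0^T\!\!\int_\R\rho^{h'}\,W(\Pi_Nu,u^h)\,dx\,dt\la m_N. \]
\end{proposition}

Let $\chi_{c,\kappa}$ be the smooth cutoff to $|\xi-c|\le2\kappa$ defined in Section \ref{not}.

\begin{proposition}[Quadrilinear estimate]\label{four}
Let $A^\pm=\chi_{b^\pm,1/100}$, where $|b^\pm|\le2\nu$ and $b^+-b^-\ge\frac1{10}$. For $N\ge\nu^3$ and every small $\eta>0$,
\[ \sup_{|h|\le T^\eta}\int_0^T\!\!\int_\R\rho_{A^+\Pi_Nu}\,\rho^h_{A^-\Pi_Nu}\,dx\,dt\la T^{C\eta}m_N, \]
where $C$ is absolute.
\end{proposition}

Proposition \ref{four} counts collisions between trapped waves of different velocities. The momentum of $\Pi_Nu$ is not conserved, so the rest of the solution could conceivably send these waves back and forth many times. To exclude this we construct, between the two velocities, a frequency $c(t)$ near which there is little mass at every scale. The total flux of mass across $c(t)$ is then under control, and a monotonicity formula applies.

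The density-flux identities of Section \ref{sL}, and the positivity of their sextic term, adapt the method of Ifrim and Tataru \cite{IT} for small solutions on the line. The resonant system of Section \ref{s6} is that of \cite{HPTV}. Correcting an energy by nonresonant multilinear terms is the device used in \cite{Tak,CSYZZ}.

Section \ref{sP} collects the basic tools. In Section \ref{sE} we deduce Theorem \ref{main} from the three propositions, which are proved in Sections \ref{sL}, \ref{s6} and \ref{s4}.

\subsection{Notations}\label{not}
Constants may depend on $u_0$. We write $A\la B$ if $A\le C_\varepsilon(T^\varepsilon B+T^{-1/\varepsilon})$ for every $\varepsilon>0$. A quantity is \emph{negligible} if it is $O(T^{-\infty})$; for functions this is meant in every $H^s$. Negligible terms are omitted.

We put $|f|_y=\rho_f^{1/2}$, $D=-i\partial_x$ and $(f\otimes g)(x,y,y')=f(x,y)g(x,y')$. The \emph{spectrum} of $f$ is the support of its Fourier transform in $x$. Fix a smooth even $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Let $\chi_{c,\kappa}=\chi((D-c)/\kappa)$, $P_{\le k}=\chi_{0,k}$, $P_{>k}=1-P_{\le k}$ and $P_k=P_{\le k}-P_{\le k/2}$. We write $\xi_{ij}=\xi_i-\xi_j$ and $n_{ij}=n_i-n_j$.

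Consider a linear or multilinear multiplier in $x$ whose symbol is a bump function adapted, in fixed linear coordinates, to a box with sides $k_i$. It is a superposition of translations of its arguments, with a kernel of mass $O(1)$ that decays rapidly beyond the length $\max k_i^{-1}$. If $G\ge0$ is an expression formed from several functions, $G^\sharp$ denotes an integral of $G$ over translations of its entries against such kernels, of total mass $\la1$. For example, if $f$ has spectrum in $[c-\kappa,c+\kappa]$, then $\rho_{(D-c)f}\lesssim\kappa^2\rho_f^\sharp$.

\section{Preliminaries}\label{sP}
\subsection{Known results}
By \eqref{Tak}, for $|t|\le2T$ the part of $u$ with frequency at least $T^2$, in $x$ or in $y$, is negligible. So all dyadic sums below have $O(\log T)$ terms, and the $H^1$ bound gives
\begin{equation}\label{Linf}
\|u(t)\|_{L^\infty}\la1.
\end{equation}
We need two facts about the circle. The first is Bourgain's estimate \cite{B93}
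\begin{equation}\label{L6}
\|e^{it\partial_y^2}\phi\|_{L^6([0,2\pi]\times\T)}\lesssim_\varepsilon\|\phi\|_{H^\varepsilon(\T)}.
\end{equation}
The second is that for each integer $k\ge1$ the equation $i\phi_t+\phi_{yy}=|\phi|^2\phi$ on $\T$ conserves the integral of a gauge invariant differential polynomial in $\phi,\bar\phi$ whose quadratic part is $|\partial_y^k\phi|^2$ \cite{ZS,FT}.

If $n_4=n_1-n_2+n_3$, then $n_1^2-n_2^2+n_3^2-n_4^2=-2n_{12}n_{32}$. Hence the resonant part $R(f)$ of $|f|^2f$ on the circle has Fourier coefficients
\begin{equation}\label{R}
R(f)_n=(2\rho_f-|f_n|^2)f_n.
\end{equation}

\subsection{Morawetz estimates}
Let $V_f=p_f/\rho_f$, with $V_f=0$ where $\rho_f=0$. Expanding the squares gives
\begin{equation}\label{W}
\begin{split}
W(f,g)&=\tfrac12\|\partial_x(f\otimes\bar g)\|_{L^2_{y,y'}}^2+\tfrac12\|f_x\otimes g-f\otimes g_x\|_{L^2_{y,y'}}^2\\
&=\rho_g|(D-V_g)f|_y^2+\rho_f|(D-V_g)g|_y^2\\
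&=\rho_g|(D-V_f)f|_y^2+\rho_f|(D-V_g)g|_y^2+\rho_f\rho_g(V_f-V_g)^2.
\end{split}
\end{equation}
In particular $W^{1/2}$ is a seminorm in each entry, and
\begin{equation}\label{W2}
|\partial_x\ip fg|^2\le2W(f,g),\qquad \rho_kW(f,g)\le2\rho_gW(f,k)+2\rho_fW(k,g).
\end{equation}
If the spectra of $f$ and $g$ are at distance at least $d$, then
\begin{equation}\label{sep}
\rho_f\rho_g\lesssim d^{-2}W(f,g)^\sharp.
\end{equation}

If $(i\partial_t+\Delta)f=G$ and $\pi_f=2\rho_{f_x}-\frac12\partial_x^2\rho_f$, then
\begin{equation}\label{laws}
\partial_t\rho_f+2\partial_xp_f=2\Im\ip Gf,\qquad \partial_tp_f+\partial_x\pi_f=\Re(\ip G{f_x}-\ip{G_x}f).
\end{equation}
Moreover
\begin{equation}\label{pos}
\rho_f\pi_g+\rho_g\pi_f-4p_fp_g=2W(f,g)+\partial_x\rho_f\,\partial_x\rho_g-\tfrac12\partial_x^2(\rho_f\rho_g).
\end{equation}
Given two laws $\partial_ta+\partial_xj=r$ and $\partial_ta'+\partial_xj'=r'$, differentiation in $t$ shows that
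\begin{equation}\label{dc}
\int_{t_1}^{t_2}\!\!\int(aj'-ja')=\Big[\tfrac12\iint\operatorname{sgn}(x'-x)a(x)a'(x')\Big]_{t_1}^{t_2}+O\Big(\int_{t_1}^{t_2}\big(\|r\|_{1}\|a'\|_{1}+\|a\|_{1}\|r'\|_{1}\big)dt\Big).
\end{equation}

Put $q_f=\int|f|^4dy\ge\rho_f^2$. On a rectangle $I\times X$ define
\begin{align*}
\cM(f)&=\sup_h\int_I\int_{X\cap(X-h)}\big(W(f,f^h)+q_f\rho_f^h\big)\,dx\,dt,\\
\cN(f)&=\sup_h\int_I\int_{X\cap(X-h)}\int|\partial_x(f\bar f^h)|^2\,dy\,dx\,dt.
\end{align*}
For $f=u$ the right sides in \eqref{laws} are $0$ and $-\frac12\partial_xq_u$. Apply \eqref{dc} to the mass of $u$ and the momentum of $u^h$, add the same identity with $u$ and $u^h$ exchanged, and use \eqref{pos}. The case $h=0$ bounds $\|\rho_x\|_{L^2_{t,x}}$, and this controls the middle term of \eqref{pos} for every $h$. Since $\|\rho\|_\infty^3\lesssim\|\rho\|_1\|\rho_x\|_2^2$, we obtain on $\R\times\R$
\begin{equation}\label{Mor}
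\cM(u)+\iint(\rho_x^2+\rho^3)\,dx\,dt+\int\|\rho(t)\|_\infty^3\,dt\lesssim1.
\end{equation}

\subsection{A trace lemma}
\begin{lemma}\label{trace}
Let $(i\partial_t+\Delta)f=F$ and $(i\partial_t+\Delta)g=G$ on a time interval of length at least one. Suppose that $f$ and $g$ have spectra in $|\xi|\lesssim\mu$ and $|\xi|\lesssim\mu'$, where $1\le\mu'\le\mu$. With $L^2$ norms in all variables, put $\Sigma=\sup_h(\|F\otimes g^h\|^2+\|f\otimes G^h\|^2)$. Then
\begin{align*}
\sup_h\|fg^h\|^2&\lesssim(\mu\mu')^{1/2}\sup_h\|f\otimes g^h\|^2+\Sigma,\\
\sup_h\|\partial_x(f\bar g^h)\|^2&\lesssim\mu^2\sup_h\iint W(f,g^h)+\Sigma.
\end{align*}
\end{lemma}
\begin{proof}
Let $\mathcal L=\partial_x^2+\partial_y^2+\partial_{y'}^2$ and $\omega\ge1$. For fixed $\xi$ and $n+n'$, the time frequencies of $e^{it\mathcal L}H_0$ are a constant minus $(n-n')^2/2$. An interval of length $\omega$ contains $O(\omega^{1/2})$ of them. So on a time interval of length $\sim1/\omega$, the restriction of $e^{it\mathcal L}H_0$ to $y=y'$ has squared norm $O(\omega^{-1/2}\|H_0\|^2)$. Use Duhamel's formula on each such interval and average over the initial time. This gives
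\[ \|H|_{y=y'}\|^2\lesssim\omega^{1/2}\big(\|H\|^2+\omega^{-2}\|(i\partial_t+\mathcal L)H\|^2\big). \]
For $H=f\otimes g^h$ we have $(i\partial_t+\mathcal L)H=2f_x\otimes g_x^h+F\otimes g^h+f\otimes G^h$. The choice $\omega=\mu\mu'$ proves the first bound.

In the second bound, the mean in $y$ is controlled by \eqref{W2}. For the other modes take $\mathcal L=\partial_y^2-\partial_{y'}^2$. For fixed $n+n'\ne0$ the time frequencies are distinct integers, so the same inequality holds with $\omega$ in place of $\omega^{1/2}$. Apply it to $H=\partial_x(f\otimes\bar g^h)$ with $\omega=\mu^2$, treating $f_{xx}$ and $g_{xx}$ as sources.
\end{proof}

\section{The modified energy and proof of Theorem \ref{main}}\label{sE}
In this section we assume Propositions \ref{long}, \ref{six} and \ref{four}. Thus $u$ has spectrum in $[-\nu,\nu]$, and powers of $\nu$ are $\la1$. Fix $k\ge2$.

\subsection{The modified energy}
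Let $s$ be a symbol on the set where the alternating sum of $\zeta_j=(\xi_j,n_j)$, $1\le j\le2r$, vanishes. Denote by $\Lambda[s]$ the associated form in $u,\bar u,\dots,u,\bar u$, normalized by $\Lambda[1]=\int|u|^{2r}$. Put $\Omega_x=\xi_1^2-\xi_2^2+\cdots$ and $\Omega_y=n_1^2-n_2^2+\cdots$. Then
\[ \tfrac d{dt}\Lambda[s]=\Lambda[-i(\Omega_x+\Omega_y)s]+\Lambda[s^+], \]
where $s^+$ is the symmetrization of $i\sum_j(-1)^js(\dots,\zeta_j-\zeta_{j+1}+\zeta_{j+2},\dots)$. Define
\[ e_2=n_1^{2k},\qquad e_4=\frac{e_2^+}{i\Omega_y}1_{\Omega_y\ne0},\qquad e_6=\frac{e_4^+}{i\Omega_y}1_{\Omega_y\ne0}. \]
The polynomial $e_2^+=\frac i2(n_1^{2k}-n_2^{2k}+n_3^{2k}-n_4^{2k})$ is divisible by $\Omega_y=-2n_{12}n_{32}$. Hence $e_4$ and $e_4^+$ are $O(\max_j\langle n_j\rangle^{2k-2})$.

\begin{lemma}\label{integ}
The symbol $e_4^+$ vanishes where $\Omega_y=0$.
\end{lemma}
\begin{proof}
Let $h_4,h_6$ be the symmetric symbols of the quartic and sextic parts of the conserved quantity on $\T$ with quadratic symbol $e_2$. Conservation gives $e_2^+=i\Omega_yh_4$ and $h_4^+=i\Omega_yh_6$. So $z=h_4-e_4$ is supported in $\{\Omega_y=0\}$, and its quartic form on $\T$ depends only on the moduli of the Fourier coefficients. On the sextic set $\{\Omega_y=0\}$, a term of $z^+$ can be nonzero only if the inserted triple is resonant. Therefore $z^+1_{\Omega_y=0}$ is the symbol of the derivative of that form along $i\dot\phi=R(\phi)$. This flow preserves the moduli, so $z^+1_{\Omega_y=0}=0$. Also $h_4^+1_{\Omega_y=0}=0$.
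\end{proof}

On the quartic set define $\theta=0$ if $n_{12}n_{32}=0$. Otherwise put
\begin{equation}\label{theta}
\theta=\chi(\xi_{12}/r)\chi(\xi_{32}/r),\qquad r=\begin{cases}1/4,&|n_{12}n_{32}|\le200\nu^2,\\4\nu,&|n_{12}n_{32}|>200\nu^2.\end{cases}
\end{equation}
The symbol $\theta/(\Omega_x+\Omega_y)$ and its $\xi$-derivatives are $\la|n_{12}n_{32}|^{-1}$. By Cauchy--Schwarz, with $f_2$ in one factor and $f_1f_3f_4$ in the other,
\begin{equation}\label{l2}
\sum_{n_4=n_1-n_2+n_3,\ n_{12}n_{32}\ne0}\frac{\prod_j|f_j(n_j)|}{|n_{12}n_{32}|}\lesssim\prod_{j=1}^4\|f_j\|_{\ell^2}.
\end{equation}
Let $\tilde e_4=-\theta\Omega_xe_4/(\Omega_x+\Omega_y)$ and $\mathcal E=\Lambda[e_2]+\Lambda[e_4+\tilde e_4]+\Lambda[e_6]$. By Lemma \ref{integ},
\begin{equation}\label{dE}
\tfrac d{dt}\mathcal E=\Lambda[-i(1-\theta)\Omega_xe_4]+\Lambda[\tilde e_4^+-i\Omega_xe_6]+\Lambda[e_6^+].
\end{equation}

Let $s$ be one of $e_4,\tilde e_4,e_6,\tilde e_4^+,\Omega_xe_6,e_6^+$. For $|\xi_j|\lesssim\nu$, all $\xi$-derivatives of $s$ are $\la s^*(n)$, where
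\begin{equation}\label{maj}
\sum_{\max_j\langle n_j\rangle\le2N}s^*(n)\prod_j|f_j(n_j)|\la N^{2k-1}\prod_j\|f_j\|_{\ell^2},\qquad N\le T^2.
\end{equation}
For $e_4$ this is Young's inequality. For $\tilde e_4$ it holds with $N^{2k-2}$, by \eqref{l2}. For $e_6$ it also holds with $N^{2k-2}$: apply \eqref{L6} on each level set of $\Omega_y$ and sum $1/|\Omega_y|$. Passing from $s$ to $s^+$ costs a factor $N$, by Young's inequality.

\subsection{The proof of Theorem \ref{main}}
We restrict each form to $N\le\max_j\langle n_j\rangle<2N$ and first suppose that $N\ge100\nu^3$. Put $v=\Pi_{N/10}u$ and $m=m_{N/10}$. The two factors with the largest $|n_j|$ may be replaced by $v$; we call them \emph{marked}. We show that each correction in $\mathcal E$, and the time integral of each term in \eqref{dE}, is $\la N^{2k-1}m$.

For the corrections this follows from \eqref{maj} and \eqref{Linf}. The octic term is $\la N^{2k-1}m\int\|\rho\|_\infty^3dt$, and \eqref{Mor} applies.

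\emph{The quartic term.} Here $0<|n_{12}n_{32}|\le200\nu^2$. So $(n_{12},n_{32})$ takes $\la1$ values, and all four factors may be replaced by $v$. Moreover $|\xi_{12}|=|\xi_{34}|\ge\frac14$ or $|\xi_{32}|=|\xi_{14}|\ge\frac14$. Split each factor into $\la1$ pieces with spectra of length $1/100$. The symbol is smooth at unit scale, so translations larger than $T^\eta$ are negligible. Cauchy--Schwarz and Proposition \ref{four} give $T^{C\eta}N^{2k-2}m$ for every $\eta>0$.

\emph{The sextic term.} Its symbol depends only on the differences $\xi_{ij}$, and it vanishes to second order when all $\xi_j$ are equal. At any other point, at most four $\xi_j$ share a value, because the alternating sum vanishes. So there are two disjoint pairs $\{a,b\}$, $\{c,d\}$ with $\xi_{ab}\xi_{cd}\ne0$. We can arrange that neither pair consists of the two marked indices. Indeed, $\xi_{ab}\xi_{cd}=\xi_{ac}\xi_{bd}-\xi_{ad}\xi_{bc}$, so one of the other two pairings of these four indices also works.

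Decompose dyadically in $\max|\xi_{ij}|$, and then into finitely many cones. The region $\max|\xi_{ij}|\le1/T$ contributes $\la T^{-1}N^{2k-1}m$. On every other piece the symbol is $\xi_{ab}\xi_{cd}$ times a bump function of size $\la s^*(n)$. By \eqref{W}, the multiplier $\xi_{ab}$ turns a pair $(f,g)$ into a sum of two tensor products, each of norm at most $W(f,g)^{1/2}$. Attach one of the two remaining factors to each pair, so that each triple contains one marked factor. By \eqref{maj} and Cauchy--Schwarz, the contribution is
\[ \la N^{2k-1}\sup_{h,h'}\iint\big(\rho^{h'}W(v,u^h)+\rho_v^{h'}W(u,u^h)\big)\la N^{2k-1}m. \]
We used Proposition \ref{six}, \eqref{Mor}, and the Bernstein bound $\rho_v\la m$.

If $N<100\nu^3$, the same arguments with \eqref{Mor} and \eqref{sep} in place of the two propositions give $\la1$. Let $Z=\sup_{[0,T]}\|\partial_y^ku\|_2^2$. Since $m_{N/10}\lesssim\min(1,ZN^{-2k})$,
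\[ Z\la1+\sum_NN^{2k-1}\min(1,ZN^{-2k})\lesssim1+Z^{1-\frac1{2k}}. \]
Thus $Z\la1$. Together with Proposition \ref{long} and time reversal, this proves the theorem.\qed

\section{The proof of longitudinal estimate}\label{sL}
\subsection{Morawetz estimates in a frequency window}
The next two lemmas will be used with $\mathsf N(f)=|f|^2f$, and also with $\mathsf N(f)=R(f)$. In the first case let $\omega=y$. In the second, identify $f$ with the function $e^{i\vartheta\partial_y^2}f$ of $\omega=(\vartheta,y)\in\T^2$. In both cases
\[ \ip fg=\int f\bar g\,d\omega,\qquad \ip{\mathsf N(f)}g=\int|f|^2f\bar g\,d\omega, \]
and we define $q_f$ and $\cN(f)$ using $d\omega$. In the resonant case, orthogonality and \eqref{W2} give
\begin{equation}\label{res}
\rho_f^2\le q_f\le2\rho_f^2,\qquad |R(f)|_y\le2\rho_f^{1/2}q_f^{1/2},\qquad \int|\partial_x(f\bar g)|^2d\omega\lesssim W(f,g).
\end{equation}

\begin{lemma}\label{window}
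Let $t_0\in I$, $|I|\lesssim\tau$ and $1\le\tau\le T$. Let $f$ have spectrum in $[c-\lambda,c+\lambda]$, let $\kappa=\lambda/K$ with $K\ge1$, and suppose that $g=\chi_{c,\kappa}f$ satisfies
\[ (i\partial_t+\Delta)g=\chi_{c,\kappa}\mathsf N(f)+E. \]
Assume that $\lambda$, $1/\kappa$ and the Sobolev norms of $f$ and $E$ are bounded by powers of $T$. Either let $X=X'=\R$ and $L=\infty$, or let $X'$ be the interval $X$ shortened at each end by
\[ L\ge T^\eta\big(\tau(|c|+\lambda)+K\tau^{1/2}+\kappa^{-1}\big) \]
for a fixed $\eta>0$. Suppose $|\mathsf N(f)|_y\le b\,q_f^{1/2}$ on $I\times X$. With norms taken on $I\times X$, put
\begin{align*}
e&=\|\ip Eg\|_1+\kappa^{-1}\|\ip{(D-c)E}g\|_1+\kappa^{-1}\|\ip E{(D-c)g}\|_1,\\
\fa&=\int_X\rho_g(t_0)+e+K^C\Big(\frac{\cN(f)}{\lambda^2}+\frac{\|q_f\|_1}{\lambda^2\tau}+\frac{|c|+\lambda}L\|\rho_f\|_1\Big).
\end{align*}
Then, with $C$ absolute, the following hold with the left sides taken on $I\times X'$.
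\begin{enumerate}
\item[(a)] $\partial_t\rho_g+\partial_x(2p_g+J_0)=r_0$, where $|J_0|\lesssim K^C\lambda^{-1}q_f^\sharp$ and $\|r_0\|_1+\sup_t\int_{X'}\rho_g\la\fa$.
\item[(b)] $\cM(g)\la\kappa\fa\min(\fa,\|g\|_{L^\infty_tL^2}^2)+K^C\lambda^{-1}\big((\|\rho_f\|_\infty\cM(f)\cN(f))^{1/2}+b\cM(f)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: quartic densities.} For a symbol $s(\xi_1,\dots,\xi_4)$, let $Q[s](t,x)$ be the associated multiplier applied to $(f,\bar f,f,\bar f)$ and integrated in $\omega$. Thus $Q[1]=q_f$ and $\partial_xQ[s]=Q[i\Xi s]$, where $\Xi=\xi_{12}+\xi_{34}$. Put $\fd=\int|\partial_x(f\bar f)|^2d\omega$, and suppose $|\partial^\alpha s|\lesssim K^C\kappa^{-|\alpha|}$ for $|\xi_j-c|\lesssim\lambda$.

If $s$ vanishes on the diagonal $\xi_1=\dots=\xi_4$, Taylor's formula in $\xi_{12},\xi_{32},\xi_{34}$ gives
\begin{equation}\label{o1}
|Q[s]|\lesssim K^C\lambda^{-1}\big((\fd\,q_f)^{1/2}\big)^\sharp.
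\end{equation}
If $s$ vanishes there to second order, then $Q[s]=\partial_xQ'+Q''$ with
\begin{equation}\label{o2}
|Q'|\lesssim K^C\lambda^{-2}\big((\fd\,q_f)^{1/2}\big)^\sharp,\qquad |Q''|\lesssim K^C\lambda^{-2}(\fd+\tau^{-1}q_f)^\sharp.
\end{equation}
To see this, decompose dyadically in the distance $d$ to the diagonal. The region $d\le\tau^{-1/2}$ gives the term $\tau^{-1}q_f$. Split the other regions into cones, on each of which one of the products
\[ \xi_{12}\xi_{34},\qquad\xi_{14}\xi_{32},\qquad\Xi\xi_{12},\qquad\Xi\xi_{34} \]
has size $d^2$. Divide the symbol by that product. The first two cases contribute to $Q''$ and the last two to $Q'$.

\emph{Step 2: conservation laws.} Let $a(\xi)=\chi((\xi-c)/\kappa)$, and for $j=0,1$ let
\[ \phi_j(\xi,\Xi)=(\xi-c)^ja(\xi+\Xi/2)a(\xi-\Xi/2),\qquad\phi_j(\xi)=\phi_j(\xi,0). \]
By \eqref{laws}, the quartic sources for the densities $a_0=\rho_g$ and $a_1=p_g-c\rho_g$ are $Q[s_j]$, where after symmetrization
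\[ s_j=\tfrac i2\big(\phi_j(\xi_1-\tfrac\Xi2,\Xi)-\phi_j(\xi_2+\tfrac\Xi2,\Xi)+\phi_j(\xi_3-\tfrac\Xi2,\Xi)-\phi_j(\xi_4+\tfrac\Xi2,\Xi)\big). \]
The symbol $s_j+\frac i2\Xi\phi_j'(\xi_1)$ vanishes to second order on the diagonal. By \eqref{o2},
\[ \partial_ta_0+\partial_x(2p_g+J_0)=r_0,\qquad\partial_ta_1+\partial_x(\pi_g-2cp_g+J_1)=r_1, \]
where $\|r_j\|_1\la\kappa^j\fa$ and
\[ J_j=\tfrac12\Re Q[\phi_j'(\xi_1)]+O\big(K^C\lambda^{j-2}((\fd\,q_f)^{1/2})^\sharp\big). \]
If $X\ne\R$, the bound for $r_j$ holds at distance $\ge L/10$ from the ends of $X$, since translations of size $\gtrsim L$ are negligible. In that case multiply both laws by a cutoff $\zeta^2$ varying at scale $L$. The additional sources are again $\la\kappa^j\fa$ in $L^1$. Since $\fd\lesssim\lambda^2q_f^\sharp$, this proves (a).

\emph{Step 3: positivity.} Apply \eqref{dc} to these laws and their translates by $h$, as in the proof of \eqref{Mor}. If $X\neq\R$, use a second cutoff, supported where the mass bound in (a) is already known. The boundary terms, the sources and the last term of \eqref{pos} give the first term in (b).

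Besides the quartic expression \eqref{pos}, the left side contains $a_0^hJ_1-a_1^hJ_0$ and its mirror image. Since $\phi_1'=a^2+(\xi-c)\phi_0'$, its principal part is
\[ \tfrac12\rho_g^h\Re Q[a(\xi_1)^2]+\tfrac12\Re\ip{\rho_g^hDf_1-p_g^hf_1}{\mathsf N(f)},\qquad f_1=\phi_0'(D)f. \]
Put $\tilde a=(1-a^2/2)^{1/2}$. Up to an error of the form \eqref{o1},
\[ Q[a(\xi_1)^2]=\tfrac12q_g+\int|g|^2|\tilde a(D)f|^2d\omega\ge\tfrac12q_g. \]
This supplies the sextic part of $\cM(g)$. By Cauchy--Schwarz, this error and the errors in $J_j$ contribute $\la K^C\lambda^{-1}(\|\rho_f\|_\infty\cM(f)\cN(f))^{1/2}$. Finally, by \eqref{W},
\[ |\rho_g^hDf_1-p_g^hf_1|_y^2\le\rho_g^h\,W(f_1,g^h), \]
so the remaining term contributes $\la\kappa^{-1}b\cM(f)$.
\end{proof}

The next lemma estimates $e$.

\begin{lemma}\label{far}
Let $g$ and $\tilde f$ be images of $f$ under multipliers, and let $A$ be a multiplier, all with kernels of mass $O(1)$. Suppose that the spectrum of $g$ and the support of the symbol of $A$ lie in $[c-d/2,c+d/2]$. Suppose also that the Fourier transforms of $f$ and $\tilde f$ agree on $[c-5d,c+5d]$. Then
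\[ |\ip{A(\mathsf N(f)-\mathsf N(\tilde f))}g|\lesssim\Big(\int|P_{>d/4}(f\bar f)|^2d\omega\Big)^\sharp. \]
\end{lemma}
\begin{proof}
Let $f'=\chi_{c,d}f$ and write $|f|^2f=f'^2\bar f+(f-f')\cdot\bar f(f+f')$. After applying $A$, the first term is the same for $f$ and $\tilde f$. In the second term, only frequencies $|\xi|\ge d/2$ of $\bar f(f+f')$ contribute. Each product $(f-f')^h\bar g$ also has spectrum in $|\xi|\ge d/2$. The same holds for $\tilde f$. Now use Cauchy--Schwarz in $\omega$.
\end{proof}

\subsection{The proof of Proposition \ref{long}}
We work on $[-2T,2T]\times\R$. In this subsection $u_1=P_{\le1}u$ and $u_\mu=P_\mu u$ for dyadic $2\le\mu\le T^2$. We write $u_{\sim\mu}$ for a sum of $u_{\mu'}$ over $\mu/C\le\mu'\le C\mu$, with any fixed $C$. Let $H(\beta,\gamma)$ be the following three estimates, for all $\mu$ and all $\mu'\le\mu/8$:
\[ \|u_\mu\|_{L^\infty_tL^2}^2\la\mu^{-\beta},\qquad\sup_h\|u_\mu\otimes u_{\mu'}^h\|_2^2\la\mu^{-\beta-1}\mu'^{-1/2},\qquad\cM(u_{\sim\mu})\la\mu^{-\gamma}. \]
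The energy bound, \eqref{Mor} and \eqref{sep} give $H(\frac12,0)$. Put $\alpha=\min(\beta+\frac12,\gamma)$. We show that $H(\beta,\gamma)$ implies $H(\beta,\alpha+\frac12)$, and also $H(\alpha,\alpha+\frac12)$ if $\alpha\ge\frac12$. Iteration then makes $\beta$ arbitrarily large, which proves the proposition.

\emph{Traces.} Consider $(u_a\bar u_bu_c)\otimes u_d^h$ with $\max(a,b,c,d)\gtrsim\mu$. If one of $a,b,c$ differs from $d$ by a factor at least $8$, use \eqref{Linf} on the other two and the second hypothesis. Otherwise use \eqref{Linf} on one factor and the sextic part of $\cM$. In both cases the squared $L^2$ norm is $\la\mu^{-\alpha}$. Lemma \ref{trace} now gives
\begin{equation}\label{tr}
\sup_h\|u_\mu u_{\mu'}^h\|_2^2\la\mu^{-\alpha}\quad(\mu'\le\mu/8),\qquad\cN(u_{\sim\mu})\la\mu^{2-\alpha}.
\end{equation}

\emph{One window.} Let $\langle c\rangle\sim\mu$ and $\kappa=\epsilon\langle c\rangle$, for any fixed $\epsilon\le10^{-4}$. Apply Lemma \ref{window} with $f=\chi_{c,100\kappa}u$, $g=\chi_{c,\kappa}u$, $t_0=0$ and $\tau=T$. Then $E=\chi_{c,\kappa}(|u|^2u-|f|^2f)$.

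We claim that $e\la\mu^{-\alpha}$. If $u$ is replaced by $P_{\le C\mu}u$ in $E$, this follows from Lemma \ref{far} and \eqref{tr}. The remaining terms have two factors of comparable frequency $\mu_1\gg\mu$. If the third factor has frequency $\ll\mu_1$, use the first bound in \eqref{tr} twice. Otherwise pair $g$ with an unconjugated factor. Only frequencies $\sim\mu_1$ of the product of the other two contribute, and the second bound in \eqref{tr} applies to that product. This proves the claim.

Since $u_0\in H^\infty$, it follows that $\fa\la\mu^{-\alpha}$. So $\|u_\mu\|^2_{L^\infty_tL^2}\la\mu^{-\alpha}$ by (a). The energy bound gives $\|g\|_2^2\lesssim\mu^{-2}$ and $\rho_f\lesssim\mu^{-1}$, and we may take $b\la1$. Thus (b) yields
\begin{equation}\label{self}
\cM(g)\la\mu^{-\alpha-1/2}.
\end{equation}

\emph{Two windows.} Let $(f',g')$ be a second pair at frequency $\mu'\lesssim\mu$, and suppose that the spectra of $f$ and $f'$ are at distance $\gtrsim\mu$. Apply \eqref{dc} to the two laws (a). By Plancherel, $|\int(p_g\rho_{g'}^h-\rho_gp_{g'}^h)\,dx|\gtrsim\mu\int\rho_g\rho_{g'}^h\,dx$, and the integral on the left has a fixed sign. Since $q_f\la\rho_f$ and $q_{f'}\la\rho_{f'}$,
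\[ \mu\|g\otimes g'^h\|_2^2\la\mu^{-\alpha}\|g'\|_{L^\infty_tL^2}^2+\mu'^{-\alpha}\|g\|_{L^\infty_tL^2}^2+\mu'^{-1}\sup_{h'}\|f\otimes f'^{h'}\|_2^2. \]
The last supremum is $\la\mu^{-\alpha}$ in all cases, and $\la\mu^{-2-\gamma}$ if $\mu'\sim\mu$. For $\alpha\ge\frac12$ the right side is therefore $\la\mu^{-\alpha}\mu'^{-1/2}$. This is the second estimate in $H(\alpha,\alpha+\frac12)$.

For $\mu'\sim\mu$ and any $\alpha$, the energy bound shows that the right side is $\la\mu^{-2-\alpha}$. Split $u_{\sim\mu}$ into $O(1)$ narrow pieces. Use \eqref{self} for nearby pieces. For the other pairs use the last bound, Bernstein's inequality and \eqref{Linf}. We get $\cM(u_{\sim\mu})\la\mu^{-\alpha-1/2}$.\qed

\section{The proof of sextilinear estimate}\label{s6}
From now on $u$ has spectrum in $[-\nu,\nu]$, up to a negligible function.

\subsection{Reduction to the resonant system}
\begin{lemma}\label{nf}
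There is $w=u+B$, with spectrum in $|\xi|\lesssim\nu$, such that $(i\partial_t+\Delta)w=R(w)+F$ and, for $N\ge\nu^3$,
\begin{gather}
\rho_B\la(\rho^3)^\sharp,\qquad\rho_{\Pi_NB}\la\|\rho(t)\|_\infty^2\,\rho_{\Pi_{N/3}u}^\sharp,\label{B}\\
\|\Pi_NF\|_{L^2([0,T]\times\R\times\T)}^2\la m_N,\label{F1}\\
|P_{\le1/100}\ip{\Pi F}{w^h}|\la\Big(W(u,u)+W(u,u^h)+\int(|u|^6+|u^h|^6)\,dy\Big)^\sharp,\quad\Pi\in\{1,\Pi_N\}.\label{F2}
\end{gather}
The kernels here have length at most $O(1)$.
\end{lemma}
\begin{proof}
Let $B$ be the trilinear expression in $u,\bar u,u$ with symbol $-\theta/(\Omega_x+\Omega_y)$, where $\theta$ is given by \eqref{theta}. By \eqref{l2}, this trilinear map is bounded pointwise in $x$ on $L^2_y$, up to translations and a factor $\la1$. This gives \eqref{B}.

We have $F=F_3+F_5$. Here $F_3$ has symbol $(1-\theta)1_{0<|n_{12}n_{32}|\le200\nu^2}$. The term $F_5$ consists of $R(u)-R(w)$ and of the terms obtained by inserting $|u|^2u$ into one entry of $B$. Thus $|F_5|_y\la(\|u\|_{L^6_y}^5)^\sharp$. The energy bound and Bernstein's inequality give
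\[ \|u\|_{L^\infty_y}^2\lesssim|u|_y\|u\|_{H^1_y}\la\rho^{1/2}, \]
and the same holds for the projections of $u$ in $y$. Hence $|\Pi_NF_5|_y\la\|\rho\|_\infty^{3/2}|\Pi_{N/10}u|_y^\sharp$. With \eqref{Mor}, this proves \eqref{F1} and \eqref{F2} for $F_5$.

In $F_3$ fix one of the $\la1$ values of $(n_{12},n_{32})$. Up to translations and symmetry, each term is the product of $P_{>1/4}(u_{n_1}\bar u_{n_2})$ and $u_{n_3}$. The first factor is controlled by $(W(u,u)^{1/2})^\sharp$. In \eqref{F1} we have $|n_3|\ge N/2$, and we put $u_{n_3}$ in $L^\infty_x\ell^2$. In \eqref{F2} only frequencies $|\xi|\ge\frac15$ of $u\otimes\bar w^h$ contribute, and we use \eqref{W} and \eqref{B}.
\end{proof}

By \eqref{B} and \eqref{Mor}, $\cM(w)\la1$. By \eqref{R}, the function $v=\Pi_Nw$ satisfies
\begin{equation}\label{v}
(i\partial_t+\Delta)v=Uv+\Pi_NF,\qquad(Uv)_n=U_nv_n,\qquad U_n=2\rho_w-|w_n|^2.
\end{equation}
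On $[0,T]$ the quantities $\|v\|_2^2$, $\|v_x\|_2^2$ and $\|\rho_v\|_\infty$ are $\la m_N$.

\subsection{The proof of Proposition \ref{six}}
By \eqref{B} and \eqref{Mor} we may replace $\Pi_Nu$ by $v$. Distinguishing which of $\rho^h,\rho^{h'}$ is larger, \eqref{W2} gives
\[ \rho^{h'}W(v,u^h)\lesssim\rho^hW(v,u^h)+\rho^{h'}W(v,u^{h'})+\rho_vW(u^h,u^{h'}). \]
The last term has integral $\la m_N$. By \eqref{W} it remains to prove, for every translate of $v$, again called $v$, that
\begin{equation}\label{goal6}
\iint\rho^2|(D-V_u)v|_y^2\la m_N.
\end{equation}

\emph{Step 1: scales.} For dyadic $1/T\le k\le1$, let $\varphi_k(x)=k/(\pi(1+k^2x^2))$. Then $|\varphi_k'|\lesssim k\varphi_k$ and $\varphi_{k/2}\le2\varphi_k$. Define
\[ \rho_k=\varphi_k*\rho,\qquad V_k=\frac{\varphi_k*p_u}{\rho_k},\qquad f_k=\rho_k-\rho_{k/2}, \]
\[ \vartheta_k(x)=\int\varphi_k(x-x')\,|Du(x')-V_k(x)u(x')|_y^2\,dx',\qquad G_k=\rho_k(\vartheta_k+\varphi_k*q_u). \]
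The function $G_k$ is an average of $\frac12W(u^h,u^{h'})+\rho^hq_u^{h'}$. So \eqref{Mor} and Plancherel give
\begin{equation}\label{fk}
\iint G_k\lesssim1,\qquad\|\partial_x^jf_k\|_{L^2_{t,x}}\lesssim k^{j-1}\quad(j=0,1,2).
\end{equation}
The frequency localization of $u$ gives $\varphi_k*\rho_{u_x}\la\rho_k$. As $|f_k|\lesssim\rho_k$, we have $|f_kV_k|\la|f_k|$ up to an error that is $O(T^{-\infty})$ in $L^2$. The localization also gives
\[ \rho\la\rho_1\lesssim T^{-1}+\sum_k|f_k|. \]

Where $\rho\la T^{-1}$, the integrand of \eqref{goal6} is $\la T^{-1}(\rho_{v_x}+\rho_v)$. At any other point $\rho\la|f_k|$ for some $k$, and the integrand is
\[ \la f_k^2|(D-V_k)v|_y^2+\rho_v\,\rho\rho_k(V_u-V_k)^2. \]
By Jensen's inequality and \eqref{W}, $\rho\rho_k(V_u-V_k)^2\le\int\varphi_k(h)W(u,u^h)\,dh$. So it suffices to show, for each $k$, that
\begin{equation}\label{goalk}
\iint f_k^2|(D-V_k)v|_y^2\la m_N.
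\end{equation}

\emph{Step 2: the density $a=f_k^2$ is almost transported.} Let $D_t=\partial_t+2V_k\partial_x$. Both $D_tf_k$ and $\rho_k\partial_xV_k$ are integrals of $p_u(x')-V_k(x)\rho(x')$ against kernels of size $O(k\varphi_k(x-x'))$. Hence both are $O(kG_k^{1/2})$. The momentum law for $u$ gives
\[ \rho_kD_tV_k=-\partial_x\big(2\vartheta_k-\tfrac12\partial_x^2\rho_k+\tfrac12\varphi_k*q_u\big). \]
Here $|\partial_x\vartheta_k|\lesssim k\vartheta_k$, because $V_k(x)$ minimizes the integral defining $\vartheta_k(x)$. Therefore
\begin{align*}
r&:=\partial_ta+\partial_x(2aV_k)=O(k|f_k|G_k^{1/2}),\\
r'&:=\partial_t(aV_k)+\partial_x(2aV_k^2)=V_kr+O(kG_k+|f_k\partial_x^3\rho_k|).
\end{align*}
By \eqref{fk} and \eqref{Mor}, $\|r\|_{L^1_{t,x}}+\|r'\|_{L^1_{t,x}}\la1$. Also $\|a\|_{L^1_x}+\|aV_k\|_{L^1_x}\la\int\rho^2dx$, and this is bounded in $L^2_t\cap L^\infty_t$.

\emph{Step 3: interaction with $v$.} Consider \eqref{laws} for the equation \eqref{v}. The potential contributes nothing to the first law, and $-\sum_n\partial_xU_n|v_n|^2$ to the second. We have $\sup_n\|\partial_xU_n\|_\infty^2\la\int W(w,w)\,dx$. With \eqref{F1}, both sources are therefore $\la m_N$ in $L^2_tL^1_x$.

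Apply \eqref{dc} to the pairs of densities $(a,p_v)$ and $(\rho_v,aV_k)$, and add. By Step 2 the right side is $\la m_N$. The left side is
\[ \iint\big(2a|(D-V_k)v|_y^2-\tfrac12\rho_v\,\partial_x^2a\big), \]
and $\|\partial_x^2a\|_{L^1_{t,x}}\lesssim1$ by \eqref{fk}. This proves \eqref{goalk}.\qed

\section{The proof of quadrilinear estimate}\label{s4}
Fix $\eta>0$. Put $K=\lceil T^\eta\rceil$ and $\delta=K^{-C_0}$, where the absolute constant $C_0$ is large compared with the exponent in Lemma \ref{window}. Implicit constants may depend on $\eta$. By \eqref{B} and \eqref{Mor}, we may replace $\Pi_Nu$ by $v=\Pi_Nw$.

\subsection{Regions with a single velocity}
For dyadic $1\le\tau\le T$ let $L=\tau\delta^{-2}$, and let $\Gamma$ be a large constant depending on $\eta$. Write $W_f(x,x')=W(f,f^{x'-x})(x)$. Call a time \emph{$\tau$-good} if
\begin{equation}\label{good}
\iint_{|x-x'|\le\Gamma L}W_u(x,x')\,dx\,dx'+L\int\rho^3dx\le\delta^4.
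\end{equation}
By \eqref{Mor}, the other times form a set of measure $O(\tau\delta^{-6})$.

Call a dyadic subinterval of $[0,T]$ of length $\tau$ \emph{regular} if both adjacent intervals of the same length contain a $\tau$-good time. For each $\tau$, only $O(\delta^{-6})$ intervals are irregular. The maximal regular intervals and the irregular unit intervals cover $[0,T]$, and their number is $\la\delta^{-6}$. A unit interval contributes $\la m_N$ to Proposition \ref{four}. So it suffices to obtain the bound $\la K^Cm_N$ on $I\cap[0,T]$, where $I=[t_1,t_2]$ has $\tau$-good endpoints and $\tau\le|I|\le3\tau$.

Tile $\R$ by intervals $Y$ of length $L$. Let $X$ be the concentric interval of length $\Gamma L$, and put $M_Y=\sup_{t\in I}\int_X\rho$. The mass law gives $\sum_YM_Y\lesssim1$. On a tile with $M_Y\le T^{-10}$ we have $\rho_{A^+v}\la T^{-10}$, so these tiles contribute $\la m_N$ in total. There are $O(T^{10})$ other tiles. For each of them we shall prove
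\begin{equation}\label{goal4}
\int_{I\cap[0,T]}\int_Y\rho_{A^+v}\,\rho_{A^-v}^h\la K^Cm_NM_Y,\qquad|h|\le K.
\end{equation}

Fix such a tile, and put $\delta_Y=\min(\delta,M_Y)$. All the rapidly decaying kernels below have length $O(K^2\tau^{1/2})$, which is smaller than $L$ by a power of $T$. Each step therefore only requires shortening $X$ by $L$ at both ends. We do this $O_\eta(1)$ times without changing notation, and take $\Gamma$ so large that $X\supset5Y$ throughout.

We first claim that, on $I\times X$,
\begin{equation}\label{loc}
\cM(u)+\cM(w)+\iiint|u|^6\la\delta_Y^2.
\end{equation}
Repeat the proof of \eqref{Mor} with the densities multiplied by a cutoff at scale $L$. The cutoff produces errors $\la\tau L^{-1}M_Y^2=\delta^2M_Y^2$. By \eqref{W},
\[ |\rho(x)p_u(x')-p_u(x)\rho(x')|^2\le\rho(x)\rho(x')W_u(x,x'). \]
So the boundary terms are $\la M_Y\min(\delta^2,M_Y)$, by \eqref{good}. This bounds $\cM(u)$, and then \eqref{B} bounds $\cM(w)$. Finally $|(i\partial_t+\partial_y^2)u|_y\la|u|_y^\sharp$. So \eqref{L6} and Duhamel's formula on unit time intervals, for each fixed $x$, give $\iiint|u|^6\la\iint\rho^3$.

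Next let $c_*=\int_Xp_u/\int_X\rho$ at time $t_1$, with $c_*=0$ if the denominator vanishes. At that time
\[ \int_X\rho\cdot\int_X|(D-c_*)u|_y^2=\tfrac12\iint_{X\times X}W_u\le\delta^4. \]
One of the two factors is at most $\delta^2$. Put $\kappa_0=10^{-4}$. Using \eqref{B} and \eqref{good} for $B$, we conclude that
\begin{equation}\label{start}
\int_X\rho_{\chi_{c_0,\kappa_0}w}(t_1)\la\delta_Y\qquad\text{if }|c_0-c_*|\ge10\kappa_0.
\end{equation}

\subsection{The barrier}
Let $\kappa_j=\kappa_0K^{-j}$, and let $J$ be the least $j\ge0$ with $\kappa_j\le\tau^{-1/2}$. Then $J=O(1/\eta)$. In order to subdivide time we need an additive version of $\cM$:
\[ \cD(f)(t)=\iint_{X\times X}\frac{W_f(x,x')}{\langle x-x'\rangle}\,dx\,dx',\qquad\int_I\cD(f)\,dt\la\cM(f). \]
In the uses of $\cD$ below, the relative translation of the two entries of $W$ is distributed as a convolution of boundedly many kernels of length $\gtrsim1/\nu$. (An untranslated entry is a convolution of itself, since its spectrum is bounded.) Such a convolution is $\la\langle h\rangle^{-1}$, so that $\int_XW(f,f)^\sharp\la\cD(f)$.

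\begin{lemma}\label{barrier}
Let $|c_0|\lesssim\nu$ and $|c_0-c_*|\ge10\kappa_0$. There are nested partitions of $I$ into $K^j$ intervals $I_j$, for $0\le j\le J$, and a frequency $c_j$ for each $I_j$, with the following properties. If $I_j\subset I_{j-1}$, then $|c_j-c_{j-1}|\le\kappa_{j-1}/2$. If $g_j=\chi_{c_j,\kappa_j}w$ and
\[ \Theta_j(t)=\cD(u)+\cD(w)+\int_X\int|u|^6+\sum_{i=1}^j\kappa_i^{-2}\cD(g_{i-1}), \]
then on $I_j\times X$
\begin{equation}\label{ind}
\sup_t\int_X\rho_{g_j}\la\delta_Y\kappa_j,\qquad\cM(g_j)\la\delta_Y^2\kappa_j^3,\qquad\int_{I_j}\Theta_j\,dt\la\delta_Y\kappa_j.
\end{equation}
\end{lemma}
\begin{proof}
We use Lemma \ref{window} in the resonant case, where $\cN\lesssim\cM$ and $b\lesssim\|\rho_f\|_\infty^{1/2}$ by \eqref{res}. An inner product of two functions in the same window is unchanged by $P_{\le1/100}$. So, by \eqref{F2}, the source $F$ contributes $\la\int\Theta_0\,dt$ to $e$.

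For $j=0$ take $f=w$ and $\lambda\sim\nu$. By Cauchy--Schwarz and \eqref{loc}, $\tau^{-1}\|q_w\|_1\la\delta_Y$. Hence \eqref{loc} and \eqref{start} give $\fa\la\delta_Y$, and \eqref{ind} follows.

Assume \eqref{ind} on $I_j$. Then
\[ \int_{I_j}\Theta_{j+1}\la\delta_Y\kappa_j+K^2\delta_Y^2\kappa_j\lesssim\delta_Y\kappa_j. \]
Divide $I_j$ into $K$ intervals on which $\Theta_{j+1}$ has equal integrals. This gives the third bound for $j+1$.

Within distance $\kappa_j/2$ of $c_j$ there are $\gtrsim K$ centers of disjoint windows of width $4\kappa_{j+1}$. By orthogonality, for each $I_{j+1}$ one of these windows has mass $\la\delta_Y\kappa_{j+1}$ in $X$ at the left endpoint of $I_{j+1}$. Let $c_{j+1}$ be its center.

Apply Lemma \ref{window} on $I_{j+1}$ with $f=g_j$, $g=g_{j+1}$ and $\lambda=3\kappa_j$. With $g_{-1}=w$,
\[ E=\chi_{c_{j+1},\kappa_{j+1}}\Big(F+\sum_{i=0}^j\big(R(g_{i-1})-R(g_i)\big)\Big). \]
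Since $|c_{j+1}-c_i|\le0.6\kappa_i$, Lemma \ref{far} applies to the $i$th term with $d=\kappa_i/20$. By \eqref{res}, $e\la\int_{I_{j+1}}\Theta_j\la\delta_Y\kappa_{j+1}$.

Bernstein's inequality gives $\rho_f\la\delta_Y\kappa_j^2$. So the other terms of $\fa$ are $\la\delta_Y\kappa_{j+1}(1+K^C\delta)$, and (a) gives the first bound. By (b),
\[ \cM(g_{j+1})\la\delta_Y^2\kappa_{j+1}^3(1+K^C\delta^{1/2}). \]
The choice of $C_0$ completes the induction.
\end{proof}

Write $\kappa=\kappa_J$, $\Theta=\Theta_J$, $c(t)=c_J$ on $I_J$, and $w_d=\chi_{c(t),d}w$. If $d\le\kappa_i/10$, then $w_d=\chi_{c(t),d}g_i$. Choose the largest such $i$, or use $w$ itself if there is none. We obtain, for all $d\ge\kappa$,
\begin{equation}\label{bar}
\int_X\rho_{w_d}\la KM_Yd,\qquad d^{-2}\cD(w_d)\la\Theta(t),\qquad\int_I\Theta\,dt\la M_Y.
\end{equation}
The last bound holds because $K^J\kappa_J=\kappa_0$. The jumps of $c(t)$ fall into classes $0\le j<J$, and class $j$ consists of at most $K^{j+1}$ jumps of size $O(\kappa_j)$.

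\subsection{The proof of Proposition \ref{four}}
The supports of the symbols of $A^\pm$ leave a gap of length at least $0.06$. Choose $c_0^-<c_0^+$ in this gap, at distance at least $10\kappa_0$ from each other, from its ends, and from $c_*$. Let $c^\pm(t)$ be the corresponding barriers.

Let $a^+$ be a smooth step at scale $\kappa$, equal to $0$ for $\xi\le c^+$ and to $1$ for $\xi\ge c^++\kappa$. Let $a^-$ be the reflected step at $c^-$. After truncation at $|\xi|\gg\nu$, each is a sum of $O(\log T)$ bump functions. Put $v^\pm=a^\pm(D)v$ and $\sigma^\pm=\rho_{v^\pm}$. Between jumps, \eqref{v} gives
\begin{equation}\label{flux}
\partial_t\sigma^\pm+2\partial_xp_{v^\pm}=2\Im\ip{[a^\pm(D),U]v+a^\pm(D)\Pi_NF}{v^\pm}.
\end{equation}

Take a cutoff $\zeta$ equal to one on $3Y$ and supported in $4Y$. Take also an even function $\varphi\sim\langle x\rangle^{-2}$ with spectrum in $[-\epsilon_0,\epsilon_0]$, where $\epsilon_0\ll\kappa_0$ is absolute. For $t\in I\cap[0,T]$ define
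\[ \mathcal I(t)=\int\Psi\sigma^+dx,\qquad\Psi=\zeta^2\cdot\Big(\varphi*\int_{-\infty}^{\,\cdot}\zeta^2\sigma^-\Big). \]
With $m=m_N$, we have $\|\Psi\|_\infty+\|\partial_x\Psi\|_1\la m$ and $\mathcal I\la mM_Y$.

The transport terms in \eqref{flux} contribute to $\mathcal I'$ the quantity
\[ 2\iint\varphi(h)(\zeta\zeta^h)^2\big(p_{v^+}(\sigma^-)^h-\sigma^+p_{v^-}^h\big)\,dx\,dh\gtrsim\iint\varphi(h)\,\zeta^2\sigma^+\,(\zeta^2\sigma^-)^h\,dx\,dh. \]
The inequality is Plancherel's theorem: up to a negligible part, $\zeta v^+\otimes(\zeta\overline{v^-})^h$ has spectrum in $\xi\gtrsim1$. They also contribute terms containing $\zeta'$, whose time integral is $\la\tau L^{-1}mM_Y$. Since $A^\pm v=A^\pm v^\pm$, we have $\rho_{A^\pm v}\la\varphi*(\zeta^2\sigma^\pm)$ on $2Y$. So the time integral of the right side controls the left side of \eqref{goal4}, with a loss $K^2$.

It remains to show that the sources in \eqref{flux} and the jumps of $\mathcal I$ contribute $\la K^CmM_Y$. The functional is symmetric in the two signs. We treat the sign $+$ and drop it from $c^+$ and $a^+$.

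\emph{The source $F$.} The spectrum of $\Psi$ lies in $|\xi|\le2\epsilon_0$, up to a negligible part. By \eqref{F2}, this term contributes $\la m\int\Theta\la mM_Y$.

\emph{The commutator.} We must bound $\iint\Psi\ip{[a(D),U]v}{a(D)v}$, which is bilinear in $(U,\Psi)$. With $d\in2^{\mathbb N}\kappa$, split this pair into
\[ (P_{\le8\kappa}U,P_{\le\kappa}\Psi),\qquad(P_dU,P_{\le d/8}\Psi)\ \ (d>8\kappa),\qquad(P_{\le4d}U,P_d\Psi)\ \ (d>\kappa). \]
Set $d=\kappa$ in the first case. In each case the commutator symbol vanishes unless both copies of $v$ have frequency within $C_1d$ of $c$, for an absolute $C_1$. We may therefore replace them by $v'=\Pi_Nw_{C_1d}$, and then estimate the two halves of the commutator separately.

For the first pair, $\|P_{\le8\kappa}U_n\|_\infty\la\kappa$. By \eqref{bar}, the contribution is $\la\tau\kappa^2KmM_Y\le KmM_Y$.

For the other pairs let $w'=w_{C_2d}$, where $C_2\gg C_1$ is absolute, and let $U'$ be the potential formed from $w'$. At frequencies $O(d)$, the difference $U-U'$ involves only two factors of $w$ that are both at distance $\ge C_2d/2$ from $c$. Decompose them dyadically in this distance. By \eqref{sep} and \eqref{bar}, the contribution of $U-U'$ is $\la m\int\Theta$.

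For $(P_dU',P_{\le d/8}\Psi)$, only frequencies $\gtrsim d$ of $v'\otimes\bar v'$ contribute. Cauchy--Schwarz, \eqref{W} and \eqref{W2} bound this term by $m\int d^{-2}\cD(w')\la m\int\Theta$.

For $(P_{\le4d}U',P_d\Psi)$ we have $d\lesssim\epsilon_0$ and
\[ |P_d\Psi|\la d^{-1}\big((\varphi*(\zeta^2\sigma^-))^\sharp+m/L\big),\qquad\rho_{v'}\la dm,\qquad|U'_n|\le2\rho_{w'}. \]
If $\epsilon_0$ is small enough, the spectra of $w'$ and $v^-$ are at distance $\gtrsim1$. This is the reason for using two barriers. By \eqref{sep}, the contribution is $\la m\int\cD(w)+\tau L^{-1}m^2M_Y\la mM_Y$.

There are $O(\log T)$ values of $d$, so the commutator contributes $\la KmM_Y$ in total.

\emph{The jumps.} At a jump of class $j$ the symbol $a$ changes to some $a'$, and $\mathcal I$ changes by
\[ \Re\int\Psi\ip{(a'-a)(D)v}{(a'+a)(D)v}\,dx. \]
The first factor has spectrum within $O(\kappa_j)$ of $c$. By \eqref{bar}, the part $P_{\le\kappa_j}\Psi$ contributes $\la mKM_Y\kappa_j$. For $P_d\Psi$ with $d>\kappa_j$, only frequencies within $O(d)$ of $c$ matter in the second factor. We have $\|P_d\Psi\|_1\la m/d$. By Bernstein's inequality and \eqref{bar}, the two factors are $\la(KM_Y)^{1/2}\kappa_j$ and $\la(KM_Y)^{1/2}d$ in $L^\infty_xL^2_y$ on $X$. So the whole jump is $\la mKM_Y\kappa_j$, and all the jumps together contribute
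\[ \la\sum_{j<J}K^{j+1}\cdot mKM_Y\kappa_j\lesssim K^2mM_Y. \]

This proves \eqref{goal4}. Summing over the tiles $Y$ and over the $\la\delta^{-6}$ time intervals gives Proposition \ref{four}.\qed

\end{document}
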